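# A polynomial-time (3/2 + ε)-approximation for rotation distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The flip distance between two triangulations of a convex polygon, equivalently the rotation distance between two binary trees, is NP-hard to compute. It is easily approximated within a factor 2, and no smaller constant was known. For every ε > 0 we give a deterministic polynomial-time algorithm with approximation ratio 3/2 + ε. The proof uses the strong convexity of flip-graphs to cut an arbitrary geodesic into small pieces. A new decomposition theorem for two-page diagrams then allows these pieces to be optimized jointly.

## 1. Introduction

A *triangulation* of a convex $N$-gon $P$ is a maximal set of pairwise noncrossing diagonals. A *flip* replaces one diagonal so as to give another triangulation. The *flip distance* $d=d(T,T')$ is the least number of flips that transform $T$ into $T'$. It is the graph distance on the associahedron, and it is the rotation distance between binary trees with $N-2$ nodes [12]. Throughout, $n=|T\setminus T'|$.

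### Previous results

The problem of computing $d$ goes back to Culik and Wood [4] in 1982. Dorfer [5] proved in 2026 that it is NP-hard. Li and Xia [6] solve it in time $3.82^dN^{O(1)}$.

The elementary bounds $n\le d\le 2n$ give a 2-approximation, which Cleary and St. John [3] implement in linear time. Smaller ratios were known only for restricted inputs. Li and Zhang [7] obtain $2-2/(4(k-1)(k+6)+1)$ when every vertex meets at most $k$ diagonals, and $1.97$ for triangulations with no internal triangle. Pournin and Wang [9] showed that the popular heuristic of greedily reducing crossings can be off by a factor arbitrarily close to $3/2$. Whether any ratio below 2 is achievable in polynomial time is recorded as open in [5, §2].

### New results

We answer this question.

**Theorem 1.** *For every $\varepsilon>0$ there is a deterministic algorithm that, given triangulations $T,T'$ of a convex $N$-gon, outputs a flip sequence from $T$ to $T'$ of length at most*
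$$\min\{2n,\ 3d-2n+\varepsilon n\}\ \le\ \left(\tfrac32+\varepsilon\right)d .$$
*Its running time is $O_\varepsilon(N^c)$ for an absolute constant $c$.*

The displayed inequality holds because a minimum is at most an average and $n\le d$. Since $3d-2n=n+3(d-n)$, the algorithm also approximates the number $d-n$ of extra flips within a factor 3, up to an additive $\varepsilon n$.

The main structural tool is the following theorem. A *diagram* is a matching on $[M]=\{1,\dots,M\}$ whose pairs, called *links*, have one of two colors, such that links of the same color do not cross. The *width* of a subset of $[M]$ is the least number of intervals whose union it is. A *hierarchy* is a rooted binary tree of nonempty subsets of $[M]$, with root $[M]$, in which every internal node is the disjoint union of its two children. Logarithms are in base 2.

**Theorem 2.** *For every $\eta\in(0,1)$ there is a constant $C$ with the following property. Let $M$ be sufficiently large in terms of $\eta$, and put $w=\lceil C(\log\log M)^3\rceil$. Given a diagram on $[M]$, one can in time $M^{O(1)}$ discard at most $6\eta M$ links and compute a hierarchy such that*

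* *every node has width at most $w$;*
* *every leaf has at most $w$ points;*
* *the two ends of every retained link lie in the same leaf.*

### Method

The graph $T\cup T'$ is planar, but planar separators alone do not decompose the problem. Diagonals that are far apart in this graph can cross, which constrains the order of the flips. A geodesic can also use diagonals that join different parts.

We therefore work with *plans*, which are sequences of partial triangulations using only diagonals inside small pieces (Section 2). Every geodesic yields a cheap plan (Section 3), a cheapest plan can be found by dynamic programming (Section 4), and every plan can be turned into flips (Section 5). The dynamic program is exponential in a power of $w$, so polylogarithmic width would not suffice. Theorem 2 is proved in Section 6.

The idea of cutting geodesics into smaller ones is inspired by [9], where the cuts are exact and follow triangles. Section 5 adapts the analysis of randomized search trees [11]. Section 6 uses shifting as in [2] and recursive cheap cuts in the spirit of [1].

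We use three known facts.

**(F1)** *Strong convexity* [12, Lemma 3]. A diagonal common to two triangulations belongs to every triangulation on every geodesic between them. Hence, along a geodesic, each diagonal is present during an interval of time.

**(F2)** Between triangulations $U,U'$ one can find a flip sequence of length at most $2|U\setminus U'|$ in polynomial time. It suffices to flip both to the same fan in each face of $U\cap U'$ [4, 12].

**(F3)** *Planar separators* [8]. Consider a planar graph with $k$ vertices and nonnegative vertex weights of total at most $W$. In polynomial time its vertices can be partitioned into $X_0,X_1,X_2$ so that $|X_0|\le\sqrt{8k}$, no edge joins $X_1$ to $X_2$, and each of $X_1,X_2$ has weight at most $2W/3$.

## 2. Pieces and plans

By (F1), both $n$ and $d$ are additive when $P$ is cut along common diagonals. We may therefore assume $T\cap T'=\emptyset$, so that $n=N-3$. We may also assume that $\varepsilon<1$ and that $n$ is large in terms of $\varepsilon$, since bounded instances can be solved exactly. Asymptotic notation refers to fixed $\varepsilon$.

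List the vertices of $P$ in order. Replace each vertex by consecutive *points*, one for each incident diagonal of $T\cup T'$, ordered so that these diagonals do not cross one another. Every vertex receives a point, since otherwise its two neighbors would be joined in both triangulations. We obtain a diagram on $M=4n$ points whose two colors are $T$ and $T'$.

Apply Theorem 2 with $\eta=\varepsilon/144$. The number $\delta$ of discarded diagonals satisfies
$$3\delta\le \varepsilon n/2. \tag{1}$$

We regroup the leaves by a standard tree partition (compare [10]).

**Lemma 3.** *For each integer $s$ with $w<s\le M$ one can compute a hierarchy $\mathcal H_s$ whose nodes have width at most $2w$. It has at most $4M/s$ leaves, and each is a union of original leaves with fewer than $s$ points in total. If $s$ divides $s'$, then every leaf of $\mathcal H_{s'}$ is a union of leaves of $\mathcal H_s$.*

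*Proof.* Give each original node $Z$ the rank $\lfloor |Z|/s\rfloor$. Call an internal node *critical* if both its children have smaller rank than it has.

Process the root as follows. A node $Z$ of rank 0 becomes a leaf. If $Z$ has positive rank, descend through nodes of the same rank to a critical node $Z^*$. Split off $Z\setminus Z^*$ as a leaf if it is nonempty; it has fewer than $s$ points and width at most $2w$. Then split $Z^*$ into its two children and process them.

By induction, a node of rank $k\ge1$ produces at most $4k-1$ leaves, because the children of $Z^*$ have ranks less than $k$ with sum at most $k$.

Every critical node is reached, so the new leaves are the atoms generated by the critical nodes and their children. If $s$ divides $s'$, a node that is critical for $s'$ is critical for $s$. This gives the last assertion. ∎

Put $s=\lceil(\log M)^{1/3}\rceil$. The leaves of $\mathcal H_s$ are the **pieces**. The leaves of $\mathcal H_{s^4}$ are the **groups**.

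For $X\subseteq[M]$, let $V(X)$ be the set of vertices of $P$ having a point in $X$. A vertex is *private* to $X$ if all its points lie in $X$.

* An **$X$-chord** is a diagonal of $P$ with both ends in $V(X)$.
* An **$X$-wall** is a diagonal of $P$ with no end private to $X$.

If $X$ and $X'$ are disjoint, every $X'$-chord is an $X$-wall. If $A\subseteq X$, every $X$-wall is an $A$-wall.

Given a set $E$ of $X$-chords, an $X$-wall is *free* if it crosses no member of $E$. Write $\Phi_X(E)$ for the set of free $X$-walls.

Suppose $X$ has width at most $2w$. Then at most $4w$ vertices of $V(X)$ are not private, and the vertices outside $V(X)$ form at most $2w+1$ intervals. Regard each such vertex and each such interval as a class. The set of $X$-chords crossed by an $X$-wall depends only on the classes of its two ends. So the $X$-walls fall into at most
$$q=49w^2$$
*types*, and $\Phi_X(E)$ is always a union of types.

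A *state* of a piece $A$ is a noncrossing set of $A$-chords. A segment is *drawn* if it belongs to the state or is a side of $P$. There are three kinds of moves between states.

* A **flip**, of price 1, exchanges the diagonals of a quadrilateral whose four sides are drawn.
* An **ear move**, of price 2, adds or removes one side of a triangle whose other two sides are drawn.
* A **jump**, of price 0, adds or removes any diagonal.

A *local plan* for $A$ is a sequence of states, linked by moves, with the following properties.

**(P1)** The first state contains all retained diagonals of $T$ whose links lie in $A$. The last state contains those of $T'$.

**(P2)** Every $A$-wall is free during an interval, possibly empty, of the sequence.

**(P3)** There are at most $6q$ jumps.

Let $X$ be a union of pieces. A **plan** for $X$ consists of a local plan for each piece in $X$ and an interleaving of their moves, such that the union of the current states is always noncrossing. This union is the *joint state*. The price of a plan is the total price of its moves.

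In a plan for $X$, every $X$-wall is free during an interval, since an intersection of intervals is an interval. Consequently:

**(P4)** If $X$ has width at most $2w$, then $\Phi_X$ of the joint state changes at most $2q$ times during a plan for $X$.

The next three sections prove the following statements.

**Proposition 4.** *There is a plan for $[M]$ of price at most $3d-2n+\delta$.*

**Proposition 5.** *A cheapest plan for $[M]$ can be computed in polynomial time.*

**Proposition 6.** *From a plan for $[M]$ of price $p$ one can compute, in polynomial time, a flip sequence from $T$ to $T'$ of length at most $p+2\delta+o(n)$.*

*Proof of Theorem 1.* The three propositions give a flip sequence of length at most $3d-2n+3\delta+o(n)$. By (1), this is at most $3d-2n+\varepsilon n$ for large $n$. Output the shorter of this sequence and the one given by (F2). ∎

## 3. From a geodesic to a plan

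Fix a geodesic $T=U_0,U_1,\dots,U_d=T'$. Introduce half-integer times by setting $U_{t-1/2}=U_{t-1}\cap U_t$. By (F1), each diagonal is present during an interval of times.

Fix a piece $A$. We construct a set $\mathcal G$ of $A$-chords, starting with all of them. An $A$-wall is *free at time $t$* if it belongs to $\Phi_A(\mathcal G\cap U_t)$.

Repeat the following operation while possible. Choose an $A$-wall $\gamma$ that is free at times $t_1<t_2$ but not at some time between them. Remove from $\mathcal G$ every diagonal that crosses $\gamma$ and is present at some time between $t_1$ and $t_2$.

A removed diagonal is absent at $t_1$ and at $t_2$, so its whole lifetime lies strictly between them. After the operation, $\gamma$ is free throughout $[t_1,t_2]$, and it stays so because $\mathcal G$ only shrinks. Call the members of the final set $\mathcal G$ *good for $A$*. We have shown:

**(G1)** Every $A$-chord in $T\cup T'$ is good.

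**(G2)** Every $A$-wall is free during an interval of times.

**(G3)** Every $A$-chord of $U_t$ that is not good crosses an $A$-wall that is free at time $t$.

Suppose the $t$-th flip replaces $e$ by $f$. Call it *exceptional for $A$* if either of the following holds:

* the set of free $A$-walls is not the same at the three times $t-1$, $t-\frac12$, $t$;
* one of $e,f$ is an $A$-chord with no end private to $A$.

By (G2), at most $2q$ flips are of the first kind. By (F1), each diagonal takes part in at most two flips, so at most $2\binom{4w}{2}\le q$ flips are of the second kind. Thus at most $3q$ flips are exceptional for $A$.

**Lemma 7.** *Suppose the $t$-th flip replaces $e$ by $f$, is not exceptional for $A$, and $e$ is good for $A$. Then:*

1. *Neither $e$ nor $f$ is a chord of another piece.*
2. *Removing $e$ from $\mathcal G\cap U_{t-1}$ is an ear move.*
3. *If $f$ is also good, then replacing $e$ by $f$ in $\mathcal G\cap U_{t-1}$ is a flip.*

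*The time-reversed statements hold if $f$ is good.*

*Proof.* The same walls are free at times $t-1$, $t-\frac12$ and $t$, so we simply call them free.

(1) The chord $e$ has a private end. If $f$ had none, it would be a wall that is free at time $t-\frac12$ but not at time $t-1$. So both have an end private to $A$.

(2) Write $e=xy$ with $x$ private, and $f=ab$, in the cyclic order $x,a,y,b$. Intervals of vertices refer to this cyclic order. Call the side $xa$ *bad* if $a\notin V(A)$ or if $xa$ is an $A$-chord that is not good. Define badness of $xb$ in the same way.

If $xa$ is bad, choose a non-private vertex $u\in(x,a]$ as follows. If $a\notin V(A)$, put $u=a$. Otherwise (G3) gives a free wall $uu^*$ crossing $xa$, with $u\in(x,a)$. This wall does not cross $e$, so $u^*\in(a,y]$. If $xb$ is bad, choose $v\in[b,x)$ symmetrically.

Suppose both sides are bad. Then $uv$ is a wall crossing $e$, so it is not free. Hence it crosses a good diagonal $zz'\in U_{t-1/2}$, with $z\in(v,u)$ and $z'\in(u,v)$. Since $zz'$ does not cross $f$, the vertex $z'$ lies in $(u,a]$ or in $[b,v)$. By symmetry assume $z'\in(u,a]$. Then $u\ne a$, so the free wall $uu^*$ is defined. It separates $z$ from $z'$, a contradiction.

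We may therefore assume that $xa$ is not bad. So $a\in V(A)$ and $xa$ is drawn in $\mathcal G\cap U_{t-1}$. If $ay$ were not drawn, (G3) would give a free wall with one end in $(a,y)$ and the other in $(y,a)$. The second end is not $x$, because $x$ is private. The wall would thus cross $xy$ or $xa$, which is impossible. Hence all sides of the triangle $xay$ are drawn.

(3) All four corners of the quadrilateral lie in $V(A)$. By (G3), a side that is not drawn would cross a free wall. But a diagonal of $P$ that crosses a side of the quadrilateral also crosses $e$ or $f$, and both are good. ∎

*Proof of Proposition 4.* Each piece follows its own sequence of states $\mathcal G\cap U_t$. We simulate the flips of the geodesic in order. Say that $A$ *owns* the flip replacing $e$ by $f$ if that flip is not exceptional for $A$ and at least one of $e,f$ is good for $A$.

If a flip has an owner, Lemma 7 shows that no other piece changes its state. The owner makes one flip if both diagonals are good for it, and one ear move otherwise.

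If a flip has no owner, it is exceptional for every piece whose state changes. We remove $e$ by a jump from each piece for which it is good. We then add $f$ by a jump to each piece for which it is good.

The joint state is always contained in some $U_t$, so it is noncrossing. Conditions (P1) and (P2) follow from (G1) and (G2). Condition (P3) follows from the bound $3q$ on exceptional flips. So we have a plan, and each flip of the geodesic contributes at most 2 to its price.

Exactly $n$ flips remove a diagonal of $T$, and exactly $n$ introduce a diagonal of $T'$. At least $2n-d$ flips therefore do both, and at least $2n-d-\delta$ of these exchange two retained diagonals. If such a flip has an owner, then both links lie in the owner by Lemma 7(1), and both diagonals are good by (G1). Each of these flips thus contributes at most 1. The total price is at most
$$2d-(2n-d-\delta)=3d-2n+\delta. \qquad ∎$$

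## 4. Finding a cheapest plan

*Proof of Proposition 5.* Let $X$ be a node of $\mathcal H_s$. Divide a plan for $X$ into *phases*, the maximal periods during which $\Phi_X$ of the joint state is constant. The *trace* of the plan is the list of these constant values. By (P4), a trace consists of at most $2q+1$ sets of types, so there are $2^{O(q^2)}$ possible traces.

Working upward from the leaves, we compute a cheapest plan for each node and each attainable trace.

A piece has at most $2^{s^2}$ states. Form a directed graph whose vertices record the current state, the trace so far, and the number of jumps used. Allow only traces consistent with (P2), and at most $6q$ jumps. The edges are the moves, weighted by price. Shortest paths between states satisfying (P1) give the required local plans. The graph has size $2^{O(s^2+q^2)}$.

Now let $X$ have children $X_1,X_2$, with joint states $E_1,E_2$. The set $\Phi_X(E_1\cup E_2)$ consists of the $X$-walls in $\Phi_{X_1}(E_1)\cap\Phi_{X_2}(E_2)$.

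The two free sets also determine whether $E_1\cup E_2$ is noncrossing. Indeed, that condition is equivalent to $E_2\subseteq\Phi_{X_1}(E_1)$, so it is unaffected when $E_1$ is replaced by a joint state with the same free set. By symmetry, $E_2$ can then be replaced as well.

An interleaving of plans for $X_1$ and $X_2$ describes a monotone lattice path through pairs of phases, and every such path arises from an interleaving. By the preceding two paragraphs, the two traces and the lattice path determine whether the interleaving is a plan for $X$. They also determine its trace.

Hence, in any plan for $X$, we may replace the two subplans by the stored cheapest plans with the same traces. This preserves the trace and does not increase the price. It therefore suffices to try all pairs of stored plans and all lattice paths, which gives $2^{O(q^2)}$ possibilities.

Since $s^2+q^2=o(\log M)$, the total time is polynomial. ∎

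## 5. From a plan to a flip sequence

Fix a linear order on the vertices of $P$, unrelated to their cyclic order. For a polygon $Y$ spanned by vertices of $P$, define a triangulation $\Delta(Y)$ as follows. While more than three vertices remain, cut off the lowest one by joining its two neighbors.

A diagonal $ab$ of $Y$ belongs to $\Delta(Y)$ if and only if
$$\text{on at least one side of }ab,\text{ all other vertices of }Y\text{ are lower than both }a\text{ and }b. \tag{2}$$
Indeed, $ab$ is created exactly when one of its sides is exhausted while $a$ and $b$ remain.

**Lemma 8.** *Let a diagonal $e$ split $Y$ into polygons $Y_1,Y_2$, and let the order be uniformly random. One can construct a flip sequence between $\Delta(Y)$ and $\Delta(Y_1)\cup\{e\}\cup\Delta(Y_2)$ whose expected length is*

1. *less than $2$, if $Y_1$ is a triangle;*
2. *at most $8\ln|Y_1|$, in general.*

*Proof.* (1) Let $y$ be the vertex of $Y_1$ not on $e$. The target is the triangulation of $Y$ obtained by making $y$ lowest. Move $y$ down the order on $Y$ one position at a time.

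Consider the step in which $y$ passes $y'$, and the polygon formed by $y$, $y'$ and all higher vertices. If it has at most three vertices, or if $y,y'$ are not adjacent in it, the triangulation does not change. Otherwise it has consecutive vertices $a,y',y,b$, and the triangulation changes by the single flip replacing $ay$ by $y'b$.

The number of flips is therefore the number of diagonals of $\Delta(Y)$ at $y$. By cyclic symmetry, its expectation is $2(|Y|-3)/|Y|<2$.

(2) By (2), every diagonal of $\Delta(Y)$ that does not cross $e$ belongs to the target. By (F2), twice the number of crossing diagonals is enough flips.

Let $x$ be an end of $e$. Let $a$ be the $i$-th vertex from $x$ on one side of $e$, and $b$ the $j$-th on the other side. The side of $ab$ containing $x$ has $i+j-1$ vertices. It satisfies (2) with probability $2/((i+j)(i+j+1))$. Counting both ends of $e$, the expected number of crossing diagonals is at most
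$$2\sum_{i=1}^{|Y_1|-2}\ \sum_{j\ge1}\frac{2}{(i+j)(i+j+1)}=4\sum_{i=1}^{|Y_1|-2}\frac1{i+1}\le4\ln|Y_1|. \qquad ∎$$

*Proof of Proposition 6.* Choose one uniformly random order. Complete each joint state to a triangulation of $P$ by using $\Delta(Y)$ in each of its faces $Y$. By (P1) and (F2), joining $T$ to the first completion and the last completion to $T'$ takes at most $2\delta$ flips in total.

A move that leaves the joint state unchanged costs nothing. Now consider a flip of the plan. No other piece holds either of its diagonals, since the joint state is noncrossing both before and after it. Its quadrilateral consists of two triangular faces, so the completion changes by one flip.

An ear move costs at most 2 flips in expectation, by Lemma 8(1). So flips and ear moves together cost at most $p$ in expectation.

It remains to bound the jumps. Consider a jump that adds or removes a diagonal $e$ of the joint state, and let $X$ be the group containing the piece that jumps. Look at the two faces adjacent to $e$ when $e$ is present.

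If one of them has all its vertices in $V(X)$, then it has at most $s^4$ vertices. Lemma 8(2) bounds the expected cost by $32\ln s$. There are at most $6q\cdot4M/s$ jumps altogether.

Otherwise choose vertices $a,b\notin V(X)$, one from each face. Then $ab$ is an $X$-wall that crosses $e$ and no other diagonal of the joint state. So the jump changes $\Phi_X$ in the restriction of the plan to $X$. By (P4), there are at most $2q\cdot4M/s^4$ such jumps over all groups. Each costs at most $8\ln N\le8s^3$ in expectation.

The expected cost of all jumps is therefore
$$O\!\left(\frac{qM\log s}{s}\right)=o(n).$$

Finally, we remove the randomness. Our bound on the length is a constant plus a nonnegative linear combination of polynomially many indicators of events $ab\in\Delta(Y)$. By (2) and inclusion–exclusion, their probabilities reduce to those of events of the form "$a$ and $b$ are higher than every vertex of $Z$".

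Fix the order from the bottom upward. If $a$ or $b$ has been placed, such an event is already decided. Otherwise its conditional probability is $1/\binom{k+2}{2}$, where $k$ vertices of $Z$ are unplaced. The method of conditional expectations thus finds, in polynomial time, an order for which the bound is at most its mean. ∎

## 6. Proof of Theorem 2

A plain separator recursion has about $\log M$ levels and may discard any link at each of them. We first organize the diagram so that each link is at risk during only $O(\log\log M)$ rounds of separation.

Let $\mathcal P$ be a partition of $[M]$ into intervals, called *cells*. A *band* is a nonempty set consisting of all links of one color that join two given distinct cells. The bands are the edges of a multigraph on $\mathcal P$. Since links of one color do not cross, we have:

**(B1)** The bands of one color form a simple outerplanar graph, so there are at most $2|\mathcal P|$ of them. Both colors together form a planar multigraph.

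**(B2)** Within a cell, the ends of different bands of the same color are not interleaved.

**(B3)** A band matches points of its two cells in reversed order.

Put
$$\ell=\lceil\log M\rceil,\qquad G=\ell^4,\qquad \kappa=\lceil1/\eta\rceil,\qquad R=G^{\kappa+1}.$$

### 6.1. Making the bands form paths and cycles

**Lemma 9.** *One can discard at most $2\eta M$ links and find successively finer interval partitions $\mathcal P_0,\dots,\mathcal P_m$, from $\{[M]\}$ to the partition into singletons, such that:*

1. *each cell of $\mathcal P_{j-1}$ contains at most $R$ cells of $\mathcal P_j$;*
2. *in each $\mathcal P_j$, every cell meets at most one band of each color.*

*Proof.* The *length* of a link is the difference of its ends. Choose a residue class modulo $\kappa$ for which at most $\eta M$ links have length in one of the intervals $[G^{i-1},G^i)$ with $i\ge1$ in that class. Discard these links.

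Let $L_1>\dots>L_{m-1}$ be the powers $G^i\le M$ with $i\ge1$ in the chosen class. Put $L_0=M$ and $L_m=1$. Then $m-1\le\ell$ and $L_{j-1}/L_j\le G^\kappa$.

For $1\le j<m$ we construct $\mathcal P_j$ with cells of size at most $L_j$ and with
$$|\mathcal P_j|\le3\ell^2M/L_j. \tag{3}$$
We have $|\mathcal P_{j-1}|\le M/L_j$. This is clear for $j=1$, and otherwise it follows from (3) and $L_{j-1}=G^\kappa L_j$.

Every remaining link is either *long*, of length at least $L_j$, or *short*, of length less than $L_j/G$. Refine $\mathcal P_{j-1}$ by cutting after every multiple of $L_j$. There are now at most $2M/L_j$ cells, and no long link lies within one cell.

For the moment, consider only long links. A *slot* is a pair consisting of a cell and a color. Its *degree* is the number of bands of that color at that cell. The *defect* is the sum of $\max(\deg-1,0)$ over all slots. By (B1), the defect is initially at most $16M/L_j$.

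Put $\theta=L_j/\ell^2$. While some slot has degree at least 2, treat it as follows.

* If one of its bands has fewer than $\theta$ links, discard that band.
* Otherwise, cut its cell between its first and second bands. This is possible by (B2).

A discard lowers the defect by at least 1. A cut lowers the defect of the chosen color by 1. In the other color it splits at most one band, by (B2). The two new slots of that color together contribute no more than the old one, and at most one slot elsewhere gains 1 in degree. So a cut does not increase the defect. The links discarded in this loop therefore number at most $16M\theta/L_j=16M/\ell^2$.

To count cuts, fix a cell $K$ of $\mathcal P_{j-1}$. Let the *size* of a slot be its number of ends of long links, and sum $\max(\text{size}-\theta,0)$ over the slots inside $K$. This sum starts at most $|K|$ and never increases. Each cut inside $K$ splits a slot into two slots of size at least $\theta$, so it lowers the sum by at least $\theta$.

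Hence the loop makes at most $\ell^2|K|/L_j$ cuts inside $K$, and it terminates. Let $\mathcal P_j$ be the resulting partition. It satisfies (3), and $K$ is divided into at most $2+(1+\ell^2)G^\kappa\le R$ cells.

Now discard the short links that join different cells. At most $L_j/G$ short links pass over any cut. By (3), at most $3M/\ell^2$ are discarded. Assertion 2 now holds for $\mathcal P_j$, and later discards preserve it.

Assertion 2 is trivial for $j=0$ and $j=m$. Assertion 1 holds for $j=m$ because $L_{m-1}\le G^\kappa$. In total we discard at most $\eta M+19M/\ell\le2\eta M$ links. ∎

Let $\Gamma_j$ be the multigraph of bands on $\mathcal P_j$ at this point. These graphs remain fixed from now on. We say *surviving* when later discards are taken into account. Each component of $\Gamma_j$ is a path or an even cycle, possibly of length 2, with alternating colors.

### 6.2. Making the components small

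A band of $\Gamma_j$ is *new* if its two cells lie in one cell of $\mathcal P_{j-1}$. Otherwise it is contained in a band of $\Gamma_{j-1}$, its *parent*.

We define spanning forests $F_j\subseteq\Gamma_j$, starting with the edgeless graph $F_0$. A band of $\Gamma_j$ is *inherited* if it has a parent and that parent is in $F_{j-1}$.

A path or cycle of inherited bands projects to a walk in $F_{j-1}$. The colors alternate, so this walk never immediately reverses an edge. Such a walk in a forest is a path. Thus inherited bands form no cycle, and a path of inherited bands projects to a path of the same length.

Obtain $F_j$ by omitting one non-inherited band from each cycle of $\Gamma_j$, choosing a new band whenever the cycle has one. Omitted bands are not discarded.

Call the non-inherited bands of $F_j$ the *seeds* of level $j$. Every band of $F_j$ is contained in a unique seed, of level at most $j$. Since $\Gamma_m$ is a matching, $F_m=\Gamma_m$. So the seeds partition the links left by Lemma 9.

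**Lemma 10.** *The bands of a path of length $k$ in $F_j$ lie in at least $\log(k+1)$ different seeds.*

*Proof.* We use induction on $j$; the case $j=0$ is trivial. Suppose the path has $i$ non-inherited bands. These are $i$ different seeds of level $j$. Some subpath of inherited bands has length $k'$ with $k'+1\ge(k+1)/(i+1)$. Its projection to $F_{j-1}$ gives at least $\log(k'+1)$ seeds of smaller level. Finally $i+\log(k'+1)\ge\log(k+1)$, because $i\ge\log(i+1)$. ∎

**Lemma 11.** *There is an integer $H$ depending only on $\eta$ such that, after discarding at most $2\eta M$ further links, every surviving component of every $\Gamma_j$ has at most $H$ cells. These links can be found in polynomial time.*

*Proof.* Choose an integer $h$ with $2(1-\eta)^{\log h}\le\eta$. Mark each seed independently with probability $\eta$. Call a path of $F_j$ *clean* if none of its bands lies in a marked seed.

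Discard all marked seeds. Also discard every seed of level $j$ that is an end band of a clean path of length $h$ in $F_j$.

A seed is an end band of at most two paths of length $h$ in its forest. By Lemma 10, each is clean with probability at most $(1-\eta)^{\log h}$. So every link is discarded with probability at most $2\eta$. Applying conditional expectations to this union bound gives a deterministic choice of marks that discards at most $2\eta M$ links.

Suppose a path of length $2h$ survives in some $F_j$. As long as all its bands are inherited, project it to the preceding level. The projection also survives, since it lies in the same seeds. Eventually we reach a surviving path of length $2h$ that contains a seed of its own level. That seed is an end band of a clean subpath of length $h$, so it was discarded. This is a contradiction.

The surviving components of $F_j$ therefore have at most $2h$ cells. Each component of $\Gamma_j$ has at most one band outside $F_j$, so $H=4h$ works. ∎

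### 6.3. Columns

For $j\ge1$, a *column* of level $j$ is a component of the graph on $\mathcal P_j$ formed by all inherited bands, surviving or not. A column has at most one cell inside each cell of $\mathcal P_{j-1}$, because it projects to a path. A link left by Lemma 9 is *active at level $j$* if its ends lie in different columns of that level.

**Lemma 12.**

1. *The columns of level $j$ can be linearly ordered so that the subcells of each cell of $\mathcal P_{j-1}$ appear either from left to right or from right to left.*
2. *Every link is active at no more than two levels.*

*Proof.* (1) Let $I_1,\dots,I_k$ be a component of $F_{j-1}$, in path order. Read the subcells of $I_i$ from left to right for odd $i$, and from right to left for even $i$. By (B3), the inherited bands between $I_i$ and $I_{i+1}$ form an order-preserving matching.

So once the columns meeting $I_1,\dots,I_i$ are ordered, those that continue into $I_{i+1}$ are already in the correct order there. Insert the columns that start in $I_{i+1}$ at consistent positions. Finally, concatenate the orders for the different components.

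(2) An active link lies in a non-inherited band. A link lies in a new band at exactly one level, and in a seed at exactly one level. It therefore suffices to show that an omitted band $\beta$ of $\Gamma_j$ that is not new has both its cells in one column.

By our choice of omitted bands, the cycle containing $\beta$ has no new band. It thus projects to an alternating closed walk, which winds around a cycle $Z$ of $\Gamma_{j-1}$.

Following sub-bands once around $Z$ defines a partial map on the subcells of a fixed cell of $Z$. By (B3), this map is a composition of an even number of order reversals, so it is increasing. A periodic point of an increasing map is fixed. Hence the cycle containing $\beta$ winds around $Z$ exactly once.

Exactly one band of $Z$ lies outside $F_{j-1}$. So $\beta$ is the only non-inherited band of its cycle, and its two cells are joined by inherited bands. ∎

### 6.4. Building the hierarchy

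Call a set of points *closed* if no surviving link leaves it. A *block* of level $j$ is a closed union of at most $H$ cells of $\mathcal P_j$. The root $[M]$ is a block of level 0. For $j=1,\dots,m$ we split each block of level $j-1$ obtained so far into blocks of level $j$. The blocks of level $m$ will be the leaves.

Put
$$D=1+\lceil\log_{3/2}(2HR)\rceil,\qquad r=\lceil144HD^2/\eta^2\rceil .$$
Then $D=O_\eta(\log\log M)$.

Let $Q$ be a block of level $j-1$. Call its at most $H$ cells of $\mathcal P_{j-1}$ its *rows*. From now on, cells, columns and activity refer to level $j$. The block $Q$ contains at most $HR$ cells.

Let $\alpha(Q)$ be the number of points of $Q$ that are ends of active links. Give each cell of $Q$ the weight $1/(HR)$, plus the fraction of these $\alpha(Q)$ points that it contains. This fraction is taken to be 0 if $\alpha(Q)=0$. The total weight is at most 2.

Starting with $X=Q$, apply the following round recursively to nonempty closed unions of cells $X$. Let $W$ be the weight of $X$.

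**Step 1.** Call a cell *heavy* if its weight exceeds $W/(rH)$. Split off, one at a time, the surviving components of $\Gamma_j$ that contain heavy cells of $X$. There are at most $rH$ of them, and by Lemma 11 each is a block of level $j$. Let $X'$ be the remainder. If it is empty, stop.

**Step 2.** Each column has at most $H$ cells in $X'$, and hence weight at most $W/r$ there. Scan the columns meeting $X'$ in the order of Lemma 12. Collect their cells in $X'$ into *slabs*, ending a slab as soon as its weight reaches $W/r$. This gives at most $r$ slabs, each of weight at most $2W/r$.

**Step 3.** By Lemma 12(1), the intersection of a slab with a row consists of consecutive points of $X'$. Take the at most $rH$ nonempty intersections as vertices, and the surviving links as edges. This graph is planar, as in (B1).

Contract all inactive links. The graph remains planar. An inactive link lies within one column, so each resulting vertex lies within one slab and has weight at most $2W/r$.

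By (F3), we can partition $X'$ into unions of cells $X_0,X_1,X_2$ with the following properties. No surviving link joins $X_1$ to $X_2$, and every surviving link between different parts is active. Each of $X_1,X_2$ has weight at most $2W/3$. The weight of $X_0$ is at most
$$\sqrt{8rH}\cdot\frac{2W}{r}\ \le\ 6W\sqrt{H/r}\ \le\ \frac{\eta W}{2D}. \tag{4}$$

**Step 4.** Discard all active links with an end in $X_0$. Now $X_0,X_1,X_2$ are closed. Split $X'$ into them by at most two binary splits, and recurse on the nonempty ones.

**Depth.** Each recursive call has weight at most $2W/3$, and every cell has weight at least $1/(HR)$. So there are at most $D$ rounds along any branch. At the end, $Q$ has been split into blocks of level $j$.

**Discarded links.** The sets treated at one depth are disjoint and have total weight at most 2. By (4), they cause at most $\eta\alpha(Q)/D$ discards. Splitting $Q$ therefore costs at most $\eta\alpha(Q)$ links.

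The blocks of one level are disjoint. By Lemma 12(2), the sum of $\alpha(Q)$ over all blocks of all levels is at most $2M$. So this construction discards at most $2\eta M$ links. Together with Lemmas 9 and 11, the total is at most $6\eta M$.

**Width.** Removing a union of $k$ intervals from a set, or intersecting the set with such a union, increases its width by at most $k$. In one round, Step 1 removes at most $rH^2$ cells, and Step 4 intersects $X'$ with at most $rH$ intervals. Every block has width at most $H$. Hence every node of the hierarchy has width at most
$$H+2DrH^2=O_\eta\big((\log\log M)^3\big).$$

The leaves are closed and have at most $H$ points, and all steps take polynomial time. This proves Theorem 2 and completes the proof of Theorem 1. ∎

## 7. Concluding remarks

The dependence on $\varepsilon$ is very large, and the algorithm is not intended to be practical.

Apart from terms that can be made arbitrarily small, the loss occurs in one place: an ear move stands for one flip of the geodesic but is charged two flips. We do not know whether rotation distance admits a polynomial-time approximation scheme. Theorem 1 shows that, unless P = NP, approximating it cannot be NP-hard for any ratio above $3/2$.
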